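\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\p{\partial}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\l{\lambda}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cS{{\mathcal S}}
\def\so{\mathfrak{so}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{pl}[prop]{Problem}
\numberwithin{equation}{section}

\begin{document}
\title[The singular set of minimizing almost complex structures]{The singular set of an energy minimizing almost complex structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
W. He proved that an energy-minimizing almost complex structure on a Riemannian manifold of dimension $m=2n$ is smooth outside a closed set of dimension at most $m-3$. We study the regularity of this set. In dimension four it is a finite disjoint union of smooth embedded circles and isolated points, and both occur on the round sphere. In dimension six it is a smooth three-manifold outside a closed set of dimension at most two. In every dimension the top stratum is a smooth submanifold near each of its points whose density is less than twice that of the standard singularity.

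The main new tool is a sharp energy inequality for minimizing maps into $S^2$. It shows that a minimizing tangent map $\R^4\to S^2$ with a non-isolated singularity is the cylinder over $x/|x|$, as conjectured by Gianocca, Guerra and Ziener. In particular the crossings allowed by the theorem of Hardt and Lin on maps from $B^4$ to $S^2$ do not occur.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $(M,g)$ be a closed Riemannian manifold of dimension $m=2n\geq4$. Following He \cite{He}, we call a $W^{1,2}$ section $J$ of $\mathrm{End}(TM)$ \emph{admissible} if $J^2=-id$ and $g(J\cdot,J\cdot)=g$ almost everywhere. We consider minimizers of
\[
E(J)=\int_M|\nabla J|^2dv
\]
among admissible structures. The main theorem of \cite{He} says that a minimizer is smooth outside a closed set $\cS$, with a stratification
\[
\cS^0\subset\cdots\subset\cS^{m-3}=\cS,\qquad \dim\cS^k\leq k .
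\]
Here $\cS^k$ consists of the singular points at which no tangent structure is invariant along a $(k+1)$-plane. The method of Naber--Valtorta \cite{NV} adds rectifiability and sharp volume bounds; as we recall it, this was carried out for almost complex structures by Guo--Liu--Xiang \cite{GLX}. Such results do not say that any part of $\cS$ is a manifold.

More is known for harmonic maps. Hardt--Lin \cite{HL} proved that the singular set of a minimizer $B^4\to S^2$ consists locally of finitely many points and H\"older curves with finitely many crossings, and He suggests in his appendix that the same description should hold for almost complex structures on $S^4$. Mi\'skiewicz \cite{Mi} showed that in any dimension the top stratum of a minimizer into $S^2$ is a H\"older manifold. The minimizing tangent maps $\R^3\to S^2$ were classified by Brezis--Coron--Lieb \cite{BCL}. Recently Gianocca--Guerra--Ziener \cite{GGZ} and Zheng \cite{Zh} extended this to $\C P^N$, and \cite{GGZ} also treats tangent maps on $\R^4$ that are smooth away from the origin. Tangent maps on $\R^4$ with singular rays, which would model crossings, are left open in \cite[Remark 1.6]{GGZ}.

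To state our results, write $z=(x,y)\in\R^3\times\R^{m-3}$ and $\omega=x/|x|$. On $\R^{2n}=\mathbb H\oplus\C^{n-2}$ define
\begin{equation}\label{hedgehog}
\Phi_0(z)=\phi_0(\omega)=(\omega_1\mathbf i+\omega_2\mathbf j+\omega_3\mathbf k)\oplus\sqrt{-1},
\end{equation}
where quaternions act on the left. A \emph{hedgehog} is a map obtained from $\Phi_0$ by an isometry of the domain and a constant change of frame. Its singular $(m-3)$-plane is its \emph{axis}, and $\Theta_m$ denotes its density. Let $\Sigma\subset\cS$ be the set of points at which some tangent structure is a hedgehog.

\begin{thm}[Section 4]\label{main1}
Let $J$ be an energy-minimizing almost complex structure on $(M^m,g)$.
\begin{enumerate}
\item $\Sigma$ is relatively open in $\cS$ and is a $C^\infty$ embedded submanifold of dimension $m-3$. At each $p\in\Sigma$ the tangent structure is unique, and its axis is $T_p\Sigma$.
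\item Every point of $\cS\setminus\cS^{m-4}$ of density less than $2\Theta_m$ belongs to $\Sigma$.
\item If $m=4$ or $m=6$, then $\Sigma=\cS\setminus\cS^{m-4}$. Thus $\cS$ is a smooth submanifold outside a closed set of dimension at most $m-4$.
\end{enumerate}
\end{thm}

In dimension four we obtain a complete description.

\begin{thm}[Sections 4 and 5]\label{main2}
The singular set of an energy-minimizing almost complex structure on a closed four-manifold is a finite disjoint union of smooth embedded circles and points. The tangent structures are hedgehogs along the circles, and cones over Hopf fibrations at the isolated points. On the round $S^4$ there is a minimizer whose singular set is a circle, and one whose singular set is a point.
\end{thm}

The step from Theorem \ref{main1} to Theorem \ref{main2} is the following result, which confirms the conjecture in \cite[Remark 1.6]{GGZ} for the target $S^2$.

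\begin{thm}[Section 3]\label{main3}
Let $T:\R^4\to S^2$ be a minimizing harmonic map, homogeneous of degree zero, with a singular point other than the origin. Then $T(x,y)=x/|x|$ after an orthogonal change of coordinates.
\end{thm}

All the proofs are local and include harmonic maps. In particular, the interior singular set of a minimizing map from a four-manifold to $S^2$ is the disjoint union of a properly embedded smooth one-manifold and a discrete set.

The proof of Theorem \ref{main3} rests on the inequality
\[
\int|\nabla u|^2\sin^4\psi\leq2\int|\nabla\psi|^2
\]
for minimizing maps into $S^2$. Its proof uses averaged radial projections, an idea of Hardt--Kinderlehrer--Lin \cite{HKL}. We choose the averaging measure so that $x/|x|$ gives equality. Testing with a Green's function then shows that any two singular rays point in opposite directions.

Theorem \ref{main1} is proved in three steps. The first, that $\cS$ has no gaps near $\Sigma$, follows the degree argument of \cite{HL,Mi}. The second is an excess decay in the spirit of Simon \cite{Si1} and gives $C^{1,\alpha}$ regularity. We recall that a $C^{1,\alpha}$ statement for harmonic maps into $S^2$ is attributed to Simon, and we claim no priority for that case. The third step flattens $\cS$ and differentiates along it. We know of no earlier proof of $C^\infty$ regularity, even for maps into $S^2$. The classifications in \cite{GGZ,Zh} are used only for $m=6$ in Theorem \ref{main1}(3) and to identify the tangents at the isolated points in Theorem \ref{main2}. We have not been able to prove Theorem \ref{main1}(3) for $m\geq8$; see Problem \ref{problem}.

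Section 2 sets up the local problem and collects the properties of the hedgehog. Section 3 proves the energy inequality and Theorem \ref{main3}. Section 4 treats the regularity of the singular set. Section 5 contains the examples and the remaining problem.

\section{The local problem and the hedgehog}

\subsection{Minimizers in a moving frame}
Give $\so(2n)$ the inner product $\frac14\mathrm{Tr}(A^tB)$. Let $Z\cong SO(2n)/U(n)$ be the component of $\{J\in\so(2n):J^2=-id\}$ containing the image of $\phi_0$. For $n=2$ this is the unit sphere $S^2$. For $n=3$ it is $\C P^3$ with holomorphic sectional curvature $1$.

The Pfaffian of an admissible structure is a $W^{1,2}$ function with values $\pm1$, so it is locally constant. In a suitable local orthonormal frame, $J$ is therefore a map $u:\Omega\subset\R^m\to Z$, and its energy is a constant multiple of
\begin{equation}\label{local}
\int_\Omega g^{ij}\langle\p_iu+[A_i,u],\p_ju+[A_j,u]\rangle\sqrt{\det g}\,dz ,
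\end{equation}
with $A_i$ smooth and $\so(2n)$-valued. From now on $u$ minimizes \eqref{local} with respect to compactly supported changes. The integers $m\geq4$ and $n\geq2$ may be unrelated, and $A=0$ is allowed. Since the constraint $u\in Z$ does not depend on the point, composing $u$ with a bi-Lipschitz deformation of the domain gives a competitor. The symbol $\nabla$ will denote the Euclidean gradient, or the gradient on a round sphere.

Put $\ell=m-3$, $r=|x|$, $H=\{(r,y):r>0,\ y\in\R^\ell\}$, and
\[
u_{q,\rho}(z)=u\big(q+\rho\,g(q)^{-1/2}z\big),\qquad\Theta(q,\rho)=\int_{B_1}|\nabla u_{q,\rho}|^2 .
\]
A \emph{cone} is a minimizing harmonic map $\R^m\to Z$ that is homogeneous of degree zero. We use the following standard facts; see \cite[Sections 3 and 4]{He} and \cite{SU,Lu,Si2}.

\smallskip
(F1) Locally uniformly in $q$, the function $e^{C\rho}(1+\Theta(q,\rho))$ is nondecreasing in $\rho$. The density $\Theta(q)=\lim_{\rho\to0}\Theta(q,\rho)$ is upper semicontinuous. It vanishes at regular points and has a positive lower bound on $\cS$.

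(F2) If $q_k\to q$ and $\rho_k\to0$, a subsequence of $u_{q_k,\rho_k}$ converges strongly in $W^{1,2}_{loc}$ to a minimizing harmonic map $T$, and smoothly away from the singular set of $T$. Limits of singular points are singular. If the normalized energy of $T$ on $B_R$ is independent of $R$, then $T$ is a cone. The same compactness holds for cones of bounded density.

(F3) A cone is invariant along the linear subspace on which its density is at least its density at the origin. We have $\dim\cS^{m-4}\leq m-4$. At each point of $\cS\setminus\cS^{m-4}$ some tangent is, up to rotation, $\phi(x/|x|)$, where $\phi:S^2\to Z$ is a nonconstant smooth harmonic map whose homogeneous extension to $\R^3$ is minimizing.
\smallskip

We also quote two classification results.

\smallskip
(C1) If the homogeneous extension of a nonconstant harmonic map $\phi:S^2\to\C P^N$ is minimizing, then $\phi$ is an isometric embedding, the holomorphic sectional curvature being $1$. See \cite{BCL} for $N=1$, and \cite[Theorem 1.1]{GGZ} or \cite{Zh} in general.

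(C2) If the homogeneous extension of a nonconstant smooth harmonic map $S^3\to S^2$ is minimizing, then the map is the Hopf fibration up to isometries \cite[Theorem 1.2]{GGZ}.

\subsection{The hedgehog}
The space $Z$ is a compact Hermitian symmetric space. Its bisectional curvature is nonnegative and its holomorphic sectional curvature is at most $1$. The map $\phi_0$ generates $\pi_2(Z)=\mathbb Z$, and the rational curves of degree one are the conjugates of the unit sphere $\phi_0(S^2)$.

\begin{lemma}\label{gap}
A nonconstant harmonic map $\phi:S^2\to Z$ satisfies $\int|\nabla\phi|^2\geq8\pi$. If $\int|\nabla\phi|^2<16\pi$ and the homogeneous extension to $\R^3$ is minimizing, then $\phi(x/|x|)$ is a hedgehog.
\end{lemma}

\begin{proof}
We use a classical curvature argument, cf. \cite{SY}. Split $|\nabla\phi|^2=e'+e''$ into its complex linear and antilinear parts, with integrals $E'$ and $E''$. Then $E'-E''=8\pi\deg\phi$.

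The differential $\p\phi$ is a holomorphic section of $K_{S^2}\otimes\phi^*T^{1,0}Z$. If $E'>0$, it spans a holomorphic line subbundle of $\phi^*T^{1,0}Z$ of degree at least $2$. Curvature decreases in subbundles, and the antilinear part of $d\phi$ contributes nonpositively because the bisectional curvature is nonnegative. Hence the curvature of this line bundle is at most $e'/2$, and $E'\geq8\pi$. Likewise $E''=0$ or $E''\geq8\pi$.

If the energy is below $16\pi$, it follows that $\phi$ is conjugate to $\phi_0\circ f$ with $f$ a conformal diffeomorphism of $S^2$. Stationarity of the extension gives $\int\omega\,|\nabla f|^2=0$, which forces $f$ to be an isometry.
\end{proof}

Let $L$ be the Jacobi operator of $\phi_0$. Define
\[
\tau_b=r\,\p_{x_b}\Phi_0\quad(b=1,2,3),\qquad\cK=\{[B,\phi_0]:B\in\so(2n)\}.
\]
These are sections of $\phi_0^*TZ$ over $S^2$, and $\int_{S^2}\langle\tau_a,\tau_b\rangle=\frac{8\pi}3\delta_{ab}$.

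\begin{lemma}\label{kernel}
We have $L\geq0$, and $\ker L$ is the $L^2$-orthogonal sum of $\cK$ and $\mathrm{span}\{\tau_1,\tau_2,\tau_3\}$.
\end{lemma}

\begin{proof}
Orient $S^2$ so that $\phi_0$ is holomorphic. Since $Z$ is K\"ahler, $L\geq0$ and $\ker L$ consists of the holomorphic sections of
\[
\phi_0^*T^{1,0}Z=\Lambda^2\big(\cO(1)^{2}\oplus\cO^{n-2}\big).
\]
Its real dimension is $6+8(n-2)+(n-2)(n-3)$. It contains $\cK$ and the $\tau_b$. The centralizer of $\phi_0(S^2)$ is $\mathfrak{sp}(1)\oplus\mathfrak u(n-2)$, so $\dim\cK=3+8(n-2)+(n-2)(n-3)$. The component of an element of $\cK$ tangent to $\phi_0(S^2)$ is a rotation field, whereas the $\tau_b$ are gradient fields. This gives the orthogonality, and the dimensions add up.
\end{proof}

The Jacobi operator of $\Phi_0$ is $\cL=-\p_r^2-\frac2r\p_r-\Delta_y+r^{-2}L$. Every section of $\Phi_0^*TZ$ is uniquely $V-r^{-1}X\cdot\tau$, where $X=X(r,y)\in\R^3$ and $V\perp\tau$. The last notation means that $V(r,\cdot,y)$ is $L^2(S^2)$-orthogonal to the $\tau_b$ for all $(r,y)$. With $\Delta_H=\p_r^2+\Delta_y$,
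\begin{equation}\label{split}
\cL(V-r^{-1}X\cdot\tau)=\cL V+r^{-1}(\Delta_HX)\cdot\tau,\qquad\cL V\perp\tau .
\end{equation}
Suppose that $V(r,\cdot,y)$ always lies in an $L$-invariant subspace on which $L\geq\l\geq0$. Regard $N=\|V(r,\cdot,y)\|_{L^2(S^2)}$ as a function on $\R^m$. Computing $\Delta N^2$ gives
\begin{equation}\label{kato}
\Delta N\geq\l r^{-2}N-\|\cL V\|_{L^2(S^2)}\qquad\text{where }N>0 .
\end{equation}
For a section $w$ of $\phi_0^*TZ$, integration by parts and the harmonicity of $\phi_0$ give
\begin{equation}\label{parts}
\int_{S^2}\omega_b\langle\nabla\phi_0,\nabla w\rangle=-\int_{S^2}\langle\tau_b,w\rangle .
\end{equation}

The hedgehogs form one orbit $\cH$ of $SO(2n)\times\mathrm{Isom}(\R^m)$. Those whose axis contains the origin form a compact subset $\cH_0$. Differentiating the action, we find
\begin{equation}\label{tangent}
T_{\Phi_0}\cH=\{\kappa-r^{-1}(a+By)\cdot\tau:\ \kappa\in\cK,\ a\in\R^3,\ B\in\R^{3\times\ell}\}.
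\end{equation}

\begin{lemma}\label{rigid}
Let $\Phi\in\cH_0$, and let $O\subset B_2$ be a ball of radius $c$ at distance at least $c$ from its axis. If $\Phi'\in\cH$ and $\epsilon=\sup_O|\Phi'-\Phi|$ is small, then $\Phi'$ is the image of $\Phi$ under a group element within $C\epsilon$ of the identity. The constants depend only on $m,n,c$.
\end{lemma}

\begin{proof}
Hedgehogs and their infinitesimal variations are real analytic off the axis. So restriction to a ball is injective on $\cH$ and on its tangent spaces. A hedgehog with a distant axis is almost constant on $B_2$. The lemma follows by compactness.
\end{proof}

\section{A sharp energy inequality and cones in dimension four}

\begin{prop}\label{sharp}
Let $u:\Omega\subset\R^m\to S^2$ be a minimizing harmonic map. For every compactly supported $\psi\in W^{1,2}(\Omega)$ with $0\leq\psi\leq\pi/2$,
\begin{equation}\label{ineq}
\int|\nabla u|^2\sin^4\psi\leq2\int|\nabla\psi|^2 .
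\end{equation}
\end{prop}

\begin{proof}
By truncation we may assume that $\l=\tan\psi$ is bounded. For $a\in\R^3$ put
\[
b=u+\l a,\qquad v_a=b/|b| .
\]
We average over $a$ with the probability measure $d\nu=4\pi^{-2}(1+|a|^2)^{-3}da$.

The integrals $\int(1+|a|^2)|b|^{-2}d\nu$ are bounded on $\Omega$. Indeed $\nu$ has finite second moment, and the region $|b|<1/2$, where $|a|$ is comparable to $1/\l$, contributes at most $C(\l+\l^3)$. By Fubini's theorem, for almost every $a$ we have $b\neq0$ almost everywhere and $|\nabla b|/|b|\in L^2$. For such $a$, approximation by $b/(|b|^2+\epsilon^2)^{1/2}$ shows that $v_a\in W^{1,2}$. It equals $u$ outside the support of $\psi$, so it is a competitor.

Under stereographic projection $\nu$ is the uniform measure on $S^3$, whose logarithmic potential is constant on $S^3$. The chordal distance between $\xi$ and $a$ is $2|\xi-a|(1+|\xi|^2)^{-1/2}(1+|a|^2)^{-1/2}$. After scaling we get, for $\l>0$,
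\[
\int\log|\xi+\l a|\,d\nu(a)=\tfrac12\log(|\xi|^2+\l^2)+\text{const}.
\]
Let $\Pi_b$ be the orthogonal projection onto $b^\perp$. In $\R^3$ we have
\[
|b|^{-2}\Pi_b=\tfrac12\big(\nabla^2\log|b|+(\Delta\log|b|)\,id\big),
\]
and both sides are locally integrable. Differentiating the previous formula at $\xi=u$ therefore gives
\begin{equation}\label{average}
\int\frac{\Pi_b}{|b|^2}\,d\nu=\frac{(1+2\l^2)\,id-u\otimes u}{(1+\l^2)^2}.
\end{equation}
Where $\l>0$ we have $\Pi_ba=-\l^{-1}\Pi_bu$, so that
\[
\p_iv_a=|b|^{-1}\Pi_b\big(\p_iu-\l^{-1}(\p_i\l)u\big).
\]
Since $\p_iu\perp u$, formula \eqref{average} yields
\[
\int|\nabla v_a|^2d\nu=\frac{(1+2\l^2)|\nabla u|^2+2|\nabla\l|^2}{(1+\l^2)^2}=(1-\sin^4\psi)|\nabla u|^2+2|\nabla\psi|^2 .
\]
This also holds almost everywhere on $\{\l=0\}$. Integrate over the support of $\psi$ and use the minimality of $u$.
\end{proof}

\begin{rmk}
For $u=x/|x|$ on $\R^3$ and $\psi=\arctan(1/|x|)$, both sides of \eqref{ineq} equal $2\pi^2$. So the constant is sharp. The same $\psi$ recovers the bound $\int_{S^2}|\nabla\phi|^2\leq8\pi$ of \cite{BCL} for minimizing cones on $\R^3$.
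\end{rmk}

Now let $T$ be as in Theorem \ref{main3} and put $\phi=T|_{S^3}$. At a singular point $p\in S^3$, every tangent map of $T$ is invariant in the direction $p$. By (C1) it is a hedgehog with axis $\R p$. Hence $p$ is an isolated singularity of $\phi$, since otherwise a suitable blow-up would have a singular point on the unit sphere of $p^\perp$. Moreover $\phi$ has degree $\pm1$ on small geodesic spheres about $p$, so
\begin{equation}\label{degree}
\int_{\p B_s(p)}|\nabla\phi|^2\geq8\pi\qquad\text{for small }s>0 .
\end{equation}
The degrees sum to zero, so $\phi$ has at least two singular points.

\begin{prop}\label{antipodal}
Any two distinct singular points $p_1,p_2$ of $\phi$ are antipodal.
\end{prop}

\begin{proof}
Let $\vartheta\in(0,\pi]$ be their distance in $S^3$. Define
\[
G(s)=\frac{\pi-s}{\pi\sin s},\qquad h=G(\mathrm{dist}(\cdot,p_1))+G(\mathrm{dist}(\cdot,p_2)).
\]
Then $h>0$, $h\in L^2(S^3)$ and $-\Delta h+h=4\pi(\delta_{p_1}+\delta_{p_2})$. At distance $s$ from either point,
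\[
h=\frac1s+\kappa+O(s),\qquad\kappa=G(\vartheta)-\frac1\pi .
\]
Since $\sin s<\pi-s$ on $(0,\pi)$, it suffices to prove $\kappa\leq0$. We expand both sides of \eqref{ineq} to second order.

Put $\Upsilon(\l)=\l^4/(1+\l^2)^2=\sin^4(\arctan\l)$, which is increasing. By \eqref{degree}, for a small fixed $s_0$ and for $t>0$,
\begin{align*}
\int_{S^3}|\nabla\phi|^2\,\Upsilon(th)&\geq16\pi\int_0^{s_0}\Upsilon\big(t(s^{-1}+\kappa-Cs)\big)ds\\
&=16\pi t\int_0^{s_0/t}\Upsilon(\sigma^{-1}+t\kappa-Ct^2\sigma)\,d\sigma .
\end{align*}
We have
\begin{gather*}
\int_0^\infty\Upsilon(\sigma^{-1})\,d\sigma=\int_0^\infty\frac{d\sigma}{(1+\sigma^2)^2}=\frac\pi4,\\
\int_0^\infty\Upsilon'(\sigma^{-1})\,d\sigma=\int_0^\infty\frac{4\sigma^3d\sigma}{(1+\sigma^2)^3}=1 .
\end{gather*}
For $s_0$ small, the argument of $\Upsilon$ lies in $[1/(2\sigma),2/\sigma]$, where $\Upsilon'\leq C\min(1,\sigma^{-3})$. Dominated convergence then gives, as $t\to0$,
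\begin{equation}\label{lower}
\int_{S^3}|\nabla\phi|^2\,\Upsilon(th)\geq4\pi^2t+16\pi\kappa t^2+o(t^2).
\end{equation}

Next put $\Xi(\l)=\int_0^\l(1+s^2)^{-2}ds$. Then $\Xi(\l)\leq\l$, $\Xi'(0)=1$ and $\Xi(\infty)=\pi/4$. Integrating by parts outside shrinking balls about $p_1$ and $p_2$,
\begin{equation}\label{upper}
\begin{split}
\int_{S^3}|\nabla\arctan(th)|^2&=t\int_{S^3}\nabla h\cdot\nabla\Xi(th)=t\Big(2\pi^2-\int_{S^3}h\,\Xi(th)\Big)\\
&=2\pi^2t-t^2\|h\|_{L^2}^2+o(t^2).
\end{split}
\end{equation}

Let $\rho=|z|$, and extend $h$ homogeneously of degree zero. For $0\leq\eta\in C_c^\infty(\R)$ take
\[
\psi=\arctan\big(t(\rho)h\big),\qquad t(\rho)=\epsilon\,\eta(\log\rho)/\rho .
\]
We have $|\p_\rho\psi|\leq|t'|h$. Together with \eqref{upper}, this shows that $\psi$ has finite Dirichlet integral off two rays, so $\psi\in W^{1,2}$. Now \eqref{ineq} implies
\[
\int_0^\infty\!\!\int_{S^3}|\nabla\phi|^2\Upsilon(th)\,\rho\,d\rho\leq2\int_0^\infty\Big(\int_{S^3}|\nabla\arctan(th)|^2+\rho^2t'^2\|h\|^2_{L^2}\Big)\rho\,d\rho .
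\]
Insert \eqref{lower} and \eqref{upper}. The terms linear in $t$ cancel. Dividing by $\epsilon^2$ and letting $\epsilon\to0$, we obtain
\[
16\pi\kappa\int_\R\eta^2\leq2\|h\|_{L^2}^2\int_\R\big((\eta'-\eta)^2-\eta^2\big)=2\|h\|_{L^2}^2\int_\R\eta'^2 .
\]
The ratio $\int\eta'^2/\int\eta^2$ can be arbitrarily small. Hence $\kappa\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By Proposition \ref{antipodal} we may assume that the singular set of $T$ is the line $\{x=0\}$. Then $T$ has degree $\pm1$ on every sphere $\{|x|=r\}\times\{y\}$. Its tangential energy on each of them is at least $8\pi$.

Let $\eta(r,y)\geq0$ be Lipschitz with compact support in the closed half-plane $\bar H$, and put $\psi=\arctan(\eta/r)$. A direct computation gives
\[
r^2|\nabla\psi|^2-\sin^4\psi=\frac{r^4|\nabla\eta|^2}{(r^2+\eta^2)^2}-\p_r\Big(\frac{r\eta^2}{r^2+\eta^2}\Big).
\]
In particular $\psi\in W^{1,2}(\R^4)$, and the last term integrates to zero in $r$. Subtracting the tangential energy from both sides of \eqref{ineq}, we get
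\[
\int_{\R^4}\big(|\p_rT|^2+|\p_yT|^2\big)\sin^4\psi\leq8\pi\int_H|\nabla\eta|^2\,dr\,dy .
\]
Since $H$ is two-dimensional, logarithmic cutoffs $\eta\to1$ make the right side tend to zero. Hence $\p_rT=\p_yT=0$. Thus $T$ coincides with its own tangent map at $(0,1)$, which is a hedgehog.
\end{proof}

\section{Regularity of the singular set}
We return to a minimizer $u$ of \eqref{local}. Fix $p\in\Sigma$ and choose coordinates with $g_{ij}(p)=\delta_{ij}$.

\subsection{Absence of gaps}
\begin{prop}\label{flat}
Let $q_k\in\cS$, $q_k\to p$ and $\rho_k\to0$. Every subsequential limit of $u_{q_k,\rho_k}$ lies in $\cH_0$. The singular sets of these maps converge to the axis of the limit, locally in the Hausdorff distance.
\end{prop}

\begin{proof}
The set $\cS_*=\{\Theta\geq\Theta_m\}$ is closed. By (F3) and Lemma \ref{gap} it contains $\cS\setminus\cS^{m-4}$.

We start with a remark that applies to every minimizer. Suppose it is smooth near $\{|x|=s,\ |y|\leq R\}$ and has nonzero degree on the spheres $y=\text{const}$. Then each slice $\{|x|<s\}\times\{y\}$ with $|y|\leq R$ contains a singular point. Almost every slice misses $\cS^{m-4}$, and $\cS_*$ is closed. Hence every slice contains a point of $\cS_*$.

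Let $\mathfrak d(v)$ be the $L^2(B_1)$ distance from $v$ to $\cH_0$. We claim that there is $\epsilon_0>0$ such that every cone $T$ of density $\Theta_m$ with $\mathfrak d(T)\leq\epsilon_0$ is a hedgehog. Indeed, by (F2), for small $\epsilon_0$ such a cone is smoothly close to a hedgehog away from the axis. The remark and (F3) show that $T$ is invariant along an $\ell$-plane, and Lemma \ref{gap} applies.

Assume first that $q_k\in\cS_*$. By (F1) and $\Theta(p)=\Theta_m$, we have $\Theta(q_k,s_k)\to\Theta_m$ for every sequence $s_k\to0$. So all limits of $u_{q_k,s_k}$ are cones of density $\Theta_m$. Since some tangent at $p$ is a hedgehog, there are $R_k\geq\rho_k$, tending slowly to zero, with $\mathfrak d(u_{q_k,R_k})\to0$. Suppose $\mathfrak d(u_{q_k,\rho_k})\not\to0$. By continuity, along a subsequence there are $s_k\in[\rho_k,R_k]$ at which $\mathfrak d(u_{q_k,s_k})$ equals a fixed number in $(0,\epsilon_0]$. The limit contradicts the claim.

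Thus the limits of $u_{q_k,\rho_k}$ are hedgehogs. The rescaled sets $\cS$ accumulate only on the axis. By the remark, the rescaled sets $\cS_*$ converge to all of the axis.

It remains to show that $\cS=\cS_*$ near $p$. Otherwise there are $q_k'\in\cS\setminus\cS_*$ tending to $p$. Let $q_k$ be a nearest point of $\cS_*$ and $\rho_k=|q_k-q_k'|$. After rescaling, $q_k'$ subconverges to a point of the axis, and this point is a limit of points of $\cS_*$. That contradicts the choice of $q_k$.
\end{proof}

Let $d$ denote the distance to $\cS$. Proposition \ref{flat} and elliptic regularity give
\begin{equation}\label{derivatives}
|\nabla^iu|\leq C_i\,d^{-i}\qquad(i\geq1)
\end{equation}
in a fixed neighborhood of $p$. Also, for a small fixed $\sigma$, for $q\in\cS$ near $p$ and for small $\rho$, the set $\cS\cap B_\rho(q)$ is covered by at most $\sigma^{-\ell-1/2}$ balls of radius $\sigma\rho$ centered on $\cS$. Iterating this,
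\begin{equation}\label{volume}
\mathrm{Vol}\big(\{d<s\rho\}\cap B_\rho(q)\big)\leq Cs^{5/2}\rho^m\qquad(0<s<1).
\end{equation}

\subsection{Decay of the excess}
For $q\in\cS$, let $\Omega_{q,\rho}$ be the set of points of $B_1$ at distance more than $1/10$ from the singular set of $u_{q,\rho}$. Define
\begin{gather*}
D(q,\rho)=\inf_{\Phi\in\cH}\ \sup_{\Omega_{q,\rho}}|u_{q,\rho}-\Phi|,\\
D^*(q,\rho)=\sqrt\rho+\sup\{D(q',\rho'):q'\in\cS\cap B_{2\rho}(q),\ \rho'\leq\rho\}.
\end{gather*}
By Proposition \ref{flat}, $D^*(q,\rho)\to0$ as $(q,\rho)\to(p,0)$.

\begin{lemma}\label{decay}
There is $\theta\in(0,1/8)$ such that $D(q,\theta\rho)\leq\frac12D^*(q,\rho)$ for all $q\in\cS$ near $p$ and all small $\rho$.
\end{lemma}

\begin{proof}
We will fix $\theta$ at the end, depending only on $m$ and $n$. Suppose the inequality fails along $q_k\to p$, $\rho_k\to0$. Put $u_k=u_{q_k,\rho_k}$ and $\epsilon_k=D^*(q_k,\rho_k)\to0$. The coefficients of the functional minimized by $u_k$ differ from those of the Dirichlet energy by $O(\rho_k)=o(\epsilon_k)$, together with their derivatives. After conjugations and Euclidean motions whose translation parts tend to zero, we have $|u_k-\Phi_0|\leq2\epsilon_k$ on $\Omega_{q_k,\rho_k}$. In this proof $d$ is the distance to the singular set of $u_k$.

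\emph{Step 1: the linear limit.} Let $q\in B_{3/4}$ be a singular point of $u_k$ and let $s\leq1$. The definition of $\epsilon_k$ and interior elliptic estimates give a hedgehog $\Phi_{q,s}$ with
\begin{equation}\label{whitney}
s^i|\nabla^i(u_k-\Phi_{q,s})|\leq C\epsilon_k\quad(i\leq3)\quad\text{on }\{z\in B_{3s/4}(q):d(z)>s/5\}.
\end{equation}
The change of base point in the factor $g(q)^{-1/2}$ contributes only $O(\rho_k)$ here.

The regions for $s$ and $2s$ share a ball of radius $s/10$. Doubling $s$ repeatedly and using Lemma \ref{rigid}, we join $\Phi_{q,s}$ to $\Phi_0$ in $O(1+|\log s|)$ steps, each of size $C\epsilon_k$ at its own scale. In particular the directions of their axes differ by at most $C\epsilon_k(1+|\log s|)$. Taking $s=2d(z)$ in \eqref{whitney} gives
\begin{equation}\label{tilt}
|\nabla_yu_k|\leq C\epsilon_k(1+|\log d|)\,d^{-1}\qquad\text{on }B_{1/4}.
\end{equation}
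The same chain shows that $(u_k-\Phi_0)/\epsilon_k$ is locally bounded in $C^3$ on $B_{1/4}\setminus\{x=0\}$. A subsequence converges locally in $C^2$ to a section $w$ of $\Phi_0^*TZ$ with $\cL w=0$. On $\{r>1/8\}$ the $C^2$ norm of $w$ is at most $C$. Write
\[
w=W_0+W_1-r^{-1}X\cdot\tau,\qquad W_0(r,\cdot,y)\in\cK,\quad W_1(r,\cdot,y)\perp\ker L .
\]
Each of the three terms is a Jacobi field. By \eqref{whitney}, near each sphere $\{|x|=r\}\times\{y\}$ the field $w$ differs from an element of \eqref{tangent} by $O(1)$, with the corresponding scale-invariant bounds on two derivatives. Hence $|W_1|\leq C$ and $|\nabla W_0|+|\nabla^2X|\leq C/r$. Integrating in $r$, we find on $\{r<1/6,\ |y|<1/6\}$
\begin{equation}\label{growth}
|W_1|+|X|\leq C,\qquad|W_0|+|\nabla X|\leq C|\log r| .
\end{equation}
The constants depend only on $m$ and $n$.

\emph{Step 2: the boundary condition for $X$.} By \eqref{split}, $\Delta_HX=0$. For a fixed compactly supported vector field $Y$, stationarity gives
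\[
\int|\nabla u_k|^2\,\mathrm{div}\,Y-2\langle\p_iu_k,\p_ju_k\rangle\p_iY^j=O(\rho_k).
\]
Take $Y=\chi_\sigma(r)\zeta(y)e_b$ with $b\leq3$. Here $\zeta$ is supported in $\{|y|<1/6\}$, and $\chi_\sigma(r)=\chi(r/\sigma)$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Then
\[
\int\chi_\sigma'\zeta\big(\omega_b|\nabla u_k|^2-2\langle\p_ru_k,\p_{x_b}u_k\rangle\big)=2\int\chi_\sigma\langle\nabla_yu_k,\p_{x_b}u_k\rangle\cdot\nabla\zeta+O(\rho_k).
\]
By \eqref{derivatives}, \eqref{volume} and \eqref{tilt}, the integral on the right is at most $C(\zeta)\epsilon_k\sigma^{1/3}$ in absolute value for large $k$. The integrand on the left is supported away from the axis, and its integral vanishes for $\Phi_0$. Divide by $\epsilon_k$ and let $k\to\infty$. By \eqref{parts}, the left side tends to
\[
-2\int_H\chi_\sigma'\zeta\,\p_r\Big(r\int_{S^2}\langle w,\tau_b\rangle\Big)=\frac{16\pi}3\int_H\chi_\sigma'\zeta\,\p_rX_b .
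\]
This quantity therefore tends to zero with $\sigma$.

Now let $\tilde\zeta(r,y)$ be a test function on $\{0\leq r<1/6,\ |y|<1/6\}$. Using $\Delta_HX=0$ and \eqref{growth},
\[
\int_H(1-\chi_\sigma)\nabla X\cdot\nabla\tilde\zeta=\int_H\chi_\sigma'\,\tilde\zeta(0,y)\,\p_rX+O(\sigma|\log\sigma|)\longrightarrow0 .
\]
So the even extension of $X$ across $r=0$ is harmonic. It is bounded, and thus $X=a+By+O(|z|^2)$.

\emph{Step 3: the other components.} The components of $W_0$ in a basis of $\cK$ are harmonic functions on $\R^m$ away from the axis. They grow at most logarithmically, and the axis has codimension three. So they extend harmonically, and $W_0=\kappa+O(|z|)$ with $\kappa\in\cK$.

Let $\l_1$ be the least positive eigenvalue of $L$, and choose $\gamma\in(0,1)$ with $\gamma(\gamma+1)<\l_1$. For a small fixed $r_0$ and any $\epsilon>0$, the function
\[
C(r^\gamma+|y-y_0|^2)+\epsilon/r
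\]
is a supersolution of $\Delta-\l_1r^{-2}$ on $\{0<r<r_0,\ |y-y_0|<r_0\}$. By \eqref{kato}, \eqref{growth} and the maximum principle, $\|W_1\|_{L^2(S^2)}\leq Cr^\gamma$ near the origin. Interior estimates give $|W_1|\leq Cr^\gamma$.

We have shown that on $B_{2\theta}\cap\{r>\theta/20\}$ the field $w$ is within $C\theta^\gamma$ of an element $\dot\Phi\in T_{\Phi_0}\cH$, where $C=C(m,n)$. Compare $u_k$ with a hedgehog of the form $\Phi_0+\epsilon_k\dot\Phi+o(\epsilon_k)$. This gives $D(q_k,\theta\rho_k)\leq(C\theta^\gamma+o(1))\epsilon_k$, which is a contradiction once $C\theta^\gamma<1/2$.
\end{proof}

\begin{prop}\label{C1}
There is $\alpha>0$ with the following property. Each $q\in\cS$ near $p$ has a unique tangent $\Phi_q\in\cH_0$, and
\[
\sup_{\Omega_{q,\rho}}|u_{q,\rho}-\Phi_q|\leq C\rho^\alpha
\]
for small $\rho$, uniformly in $q$. The map $q\mapsto\Phi_q$ is $C^\alpha$. Near $p$, the set $\cS$ is a $C^{1,\alpha}$ submanifold of dimension $\ell$ tangent to the axes.
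\end{prop}

\begin{proof}
If $q'\in\cS\cap B_{2\theta\rho}(q)$ and $\rho'\leq\theta\rho$, Lemma \ref{decay} gives
\[
D(q',\rho')\leq\tfrac12D^*(q',\rho'/\theta)\leq\tfrac12D^*(q,2\rho).
\]
Since $\theta<1/8$, it follows that $D^*(q,\theta\rho)\leq\frac34D^*(q,2\rho)$. Hence $D(q,\rho)\leq C\rho^\alpha$ for some $\alpha\in(0,1/2]$.

Compare almost optimal hedgehogs at the scales $\rho$ and $\rho/2$ by Lemma \ref{rigid}. In the original coordinates they differ by rotations and conjugations of size $C\rho^\alpha$, and by a translation of size $C\rho^{1+\alpha}$. Summing over dyadic scales gives $\Phi_q$ and the stated estimate. Its axis contains the origin by Proposition \ref{flat}.

For two nearby singular points $q,q'$, make the same comparison at the scale $2|q-q'|$. It gives $\mathrm{dist}(\Phi_q,\Phi_{q'})\leq C|q-q'|^\alpha$, and shows that $q'$ is within $C|q-q'|^{1+\alpha}$ of the axis through $q$. So $\cS$ is locally a graph over a subset of the axis of $\Phi_p$. By the remark in the proof of Proposition \ref{flat}, this subset contains a neighborhood of the origin. The two estimates say that the graph is $C^{1,\alpha}$.
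\end{proof}

\subsection{Higher regularity}
Choose the coordinates and the frame so that $p=0$ and $\Phi_p=\Phi_0$. Then $\cS=\{x=\xi(y)\}$ near the origin, with $\xi(0)=0$ and $\nabla\xi(0)=0$. By Proposition \ref{C1}, as $(r,y)\to0$ in $H$ the maps $z'\mapsto u((\xi(y),y)+rz')$ converge to $\Phi_0$ smoothly away from the axis.

The map $c\mapsto\int_{S^2}\langle\Phi_0(c+\omega,0),\tau(\omega)\rangle\,d\omega$ from $\R^3$ to $\R^3$ vanishes at $0$ and has differential $\frac{8\pi}3id$ there. By the implicit function theorem, for small $(r,y)\in H$ there is a unique $X(r,y)$ with $|X-\xi(y)|/r$ small such that
\begin{equation}\label{gauge}
\int_{S^2}\langle u(X(r,y)+r\omega,y),\tau_b(\omega)\rangle\,d\omega=0\qquad(b=1,2,3).
\end{equation}
It is smooth on $H$ and has boundary value $\xi$. For $i\geq1$, $r^{i-1}\nabla^iX\to0$ as $(r,y)\to0$. Thus $\Psi(x,y)=(x+X(r,y),y)$ is bi-Lipschitz near the origin and maps the axis onto $\cS$.

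Put $v=u\circ\Psi$, and let $V$ be the orthogonal projection of $v-\phi_0(\omega)$ onto $T_{\phi_0(\omega)}Z$. Then $v$ is a smooth function of $(\omega,V)$, and \eqref{gauge} says that $V\perp\tau$. For a pair $U=(X,V)$, write
\[
jU=(X,\ \nabla X,\ r\nabla^2X,\ V,\ r\nabla V,\ r^2\nabla^2V).
\]
The operation $j$ commutes with translations in $y$. We use the weighted norms
\[
\|f\|_\delta=\sup_{r>0}\ r^\delta\,\|f(z+r\,\cdot\,)\|_{C^{0,1/2}(B_{1/4})}.
\]
We write $f\in\cA_\delta$ if there is one neighborhood of the origin on which $r^{i+\delta}\nabla^if$ is bounded for each $i\geq0$. For our pair $U$, \eqref{derivatives} gives $jU\in\cA_0$. The norm $\|jU\|_0$, taken over $B_\rho$, tends to zero with $\rho$.

The pair $U$ satisfies two equations. For the first, pull back the Euler--Lagrange equation of $u$ by $\Psi$, multiply by $r^2$, and project onto $T_{\phi_0(\omega)}Z$. This gives
\begin{equation}\label{outer}
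\cE(r,y,\omega,jU)=0\qquad(r>0),
\end{equation}
where $\cE$ is smooth in all its arguments up to $r=0$.

For the second, note that the energy of $v\circ\Psi^{-1}$ is the integral over $H\times S^2$ of a smooth function of $(r,y,\omega,X,\nabla X,V,r\nabla V)$. Replacing $X$ by $X+t\zeta$ while keeping $V$ fixed gives a competitor. Hence
\begin{equation}\label{inner}
\int_H\cP\cdot\nabla\zeta+\cQ\cdot\zeta=0
\end{equation}
for all $\zeta\in C_c^\infty(\bar H;\R^3)$ supported near the origin. Here $\cP$ and $\cQ$ are integrals over $S^2$ of smooth functions of $(r,y,\omega,jU)$. Note that $\zeta$ need not vanish on $r=0$.

Let $\cE_0'$ and $\cP_0'$ be the derivatives in the jet variables at $(r,y)=0$, $jU=0$, leaving out the undifferentiated entry $X$. They are the linearizations at $\Phi_0$ for the Euclidean problem with $A=0$. We claim that, after normalizing $\cP$ and $\cQ$ by a constant factor,
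\begin{equation}\label{model}
\cE_0'[jU]=r^2\cL(V-r^{-1}X\cdot\tau),\qquad\cP_0'[jU]=\nabla X\qquad\text{if }V\perp\tau .
\end{equation}
The first formula holds because the variation of $v\circ\Psi^{-1}$ is $V-r^{-1}X\cdot\tau$. For the second, the chain rule shows that the Euclidean energy integrand on $H\times S^2$ is, up to cubic terms,
\[
(1+\omega\cdot\p_rX)|\nabla_\omega v|^2+\sum_i|r\p_iV-\p_iX\cdot\tau|^2 ,
\]
where $i$ runs over the coordinates of $H$. By \eqref{parts} and $V\perp\tau$, the terms bilinear in $X$ and $V$ integrate to zero over $S^2$. The term quadratic in $X$ integrates to $\frac{8\pi}3|\nabla X|^2$. This proves \eqref{model}.

\begin{lemma}\label{linear}
Let $0<\delta<1$. Let $U=(X,V)$ be any pair that is smooth on $\{r>0\}$ and vanishes outside $B_1$, with $V\perp\tau$ and $\|jU\|_\delta<\infty$. Suppose that $\cE_0'[jU]=f$ and
\[
\int_H\nabla X\cdot\nabla\zeta=\int_HF\cdot\nabla\zeta+F_0\cdot\zeta\qquad\text{for all }\zeta\in C_c^\infty(\bar H;\R^3),
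\]
where $F$ and $F_0$ vanish outside the unit ball. Then
\[
\|jU\|_\delta\leq C_\delta\big(\|f\|_\delta+\sup r^\delta(|F|+|F_0|)\big).
\]
\end{lemma}

\begin{proof}
Normalize the quantity in parentheses to be $1$. After reflection across $r=0$, we have $\Delta X=\mathrm{div}\,F-F_0$ on $\R^{\ell+1}$. Up to a constant, $X$ is the Newtonian potential of the right side. The integral of $|F|+|F_0|$ over any ball of radius $s$ is at most $Cs^{\ell+1-\delta}$. The usual dyadic estimate of the kernel therefore gives $[X]_{C^{0,1-\delta}}\leq C$.

By \eqref{split}, projecting $f$ onto the $\tau_b$ and their orthogonal complement gives
\[
\|r\Delta_HX\|_\delta+\|r^2\cL V\|_\delta\leq C .
\]
Interior Schauder estimates at scale $r$ now bound $\|\nabla X\|_\delta$ and $\|r\nabla^2X\|_\delta$. Integration in $r$ bounds $\|X\|_\delta$.

By \eqref{kato}, $N=\|V\|_{L^2(S^2)}$ satisfies $\Delta N\geq-Cr^{-2-\delta}$ where it is positive. We have $\Delta r^{-\delta}=-\delta(1-\delta)r^{-2-\delta}$ and $\Delta r^{-1}=0$. For $\epsilon>0$, the function $N-C_\delta r^{-\delta}-\epsilon r^{-1}$ is negative near the axis, because $\|V\|_\delta<\infty$. It is also negative outside $B_1$. If $C_\delta$ is large it has no positive interior maximum. Hence $N\leq C_\delta r^{-\delta}$, and interior Schauder estimates bound the remaining entries of $jU$.
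\end{proof}

\begin{prop}\label{smooth}
For the pair $U$ defined by \eqref{gauge}, we have $\p_y^\beta jU\in\cA_\delta$ for every multi-index $\beta$ and every $\delta>0$. Consequently, for each $k$, $\xi$ is $C^k$ in a neighborhood of the origin.
\end{prop}

\begin{proof}
We argue by induction on $k=|\beta|$. The case $k=0$ is known. Assume the statement for all orders up to $k$ and all positive exponents. Fix $\delta\in(0,1)$, a multi-index $\beta$ of length $k$, and a coordinate vector $e\in\R^\ell$. Let $\p^h$ be the difference quotient with step $he$, and put
\[
U_h=(X_h,V_h)=\p^h\p_y^\beta U,\qquad\hat U_h=(\hat X_h,\hat V_h)=\chi U_h .
\]
Here $\chi(|z|)$ is a cutoff equal to $1$ on $B_{\rho/2}$ and supported in $B_\rho$. Then $\hat V_h\perp\tau$, and $M_h=\|j\hat U_h\|_\delta$ is finite for each small $h\neq0$.

We call a quantity \emph{controlled} if its $\|\cdot\|_\delta$ norm on $B_\rho$ is bounded independently of $h$; the bound may depend on $\rho$. A difference quotient is an average of translates of $\p_e$. So the induction hypothesis bounds $X_h$ in $\cA_\delta$ and $V_h$ in $\cA_{1+\delta}$, uniformly in $h$. In particular $X_h$ and the commutator $j\hat U_h-\chi\,jU_h$ are controlled.

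Apply $\p^h\p_y^\beta$ to \eqref{outer}. The result is $\cE'_h[jU_h]+R_h=0$. For $k\geq1$, $\cE'_h$ is the derivative of $\cE$ in the jet variables along $U$. For $k=0$, it is the average of this derivative along a segment. The remainder $R_h$ is a sum of products of bounded smooth coefficients with at most $k+1$ factors. Each factor is a translate, or an average of translates, of some $\p_y^{\beta'}jU$ with $|\beta'|\leq k$. By the induction hypothesis with exponent $\delta/(k+1)$, $R_h$ is controlled.

Apart from the entry acting on $X_h$, the coefficients of $\cE'_h$ differ from those of $\cE'_0$ by at most $\varepsilon(\rho)$ in the norm $\|\cdot\|_0$ on $B_\rho$, when $|h|<\rho$. Here $\varepsilon(\rho)\to0$ as $\rho\to0$. Multiplying by $\chi$, we get
\begin{equation}\label{est1}
\|\cE_0'[j\hat U_h]\|_\delta\leq C\varepsilon(\rho)M_h+C(\rho).
\end{equation}
The same expansion of $\cP$, together with \eqref{model}, gives
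\begin{equation}\label{est2}
r^\delta\,\big|\nabla\hat X_h-\chi\,\p^h\p_y^\beta\cP\big|\leq C\varepsilon(\rho)M_h+C(\rho).
\end{equation}

Now test \eqref{inner} with $\p^{-h}\p_y^\beta(\chi\zeta)$. We obtain
\[
\int_H\chi\,\p^h\p_y^\beta\cP\cdot\nabla\zeta=-\int_H\big(\p^h\p_y^\beta\cP\cdot\nabla\chi+\chi\,\p^h\p_y^\beta\cQ\big)\cdot\zeta .
\]
On the right, $\p^h\p_y^\beta\cP$ and $\p^h\p_y^\beta\cQ$ are the $\p_e$-derivatives of averages of translates of $\p_y^\beta\cP$ and $\p_y^\beta\cQ$. These averages are $O(r^{-\delta})$, uniformly in $h$. One integration by parts in the direction $e$ puts the right side in the form $\int_HF\cdot\nabla\zeta+F_0\cdot\zeta$, with $F,F_0$ supported in $B_\rho$ and $r^\delta(|F|+|F_0|)\leq C(\rho)$.

Combining this with \eqref{est1} and \eqref{est2}, we can apply Lemma \ref{linear} to $\hat U_h$:
\[
M_h\leq C_\delta\,\varepsilon(\rho)M_h+C(\rho).
\]
Fix $\rho$ so that $C_\delta\,\varepsilon(\rho)\leq1/2$. Since $M_h$ is finite, it is bounded independently of $h$. Letting $h\to0$ gives $\p_e\p_y^\beta jU=O(r^{-\delta})$ on $B_{\rho/2}$. This function also lies in $\cA_{1+\delta}$, by the induction hypothesis. Interpolation on balls of radius $r/4$ shows that it lies in $\cA_{\delta'}$ for every $\delta'>\delta$. As $\delta$ is arbitrary, the induction is complete.

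Finally, $\p_r\p_y^\beta X=O(r^{-1/2})$ is integrable in $r$. So for each $k$, $X(r,\cdot)$ converges to $\xi$ in $C^k$ near the origin as $r\to0$.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem \ref{main1}]
Proposition \ref{C1} shows that $\Sigma$ is open in $\cS$ and that the tangent is unique at its points. By Proposition \ref{smooth}, $\Sigma$ is $C^k$ near each of its points for every $k$. Hence it is $C^\infty$, which proves (1). Part (2) follows from (F3) and Lemma \ref{gap}. For $m=4$ or $6$ the space $Z$ is $S^2$ or $\C P^3$. By (C1), the map $\phi$ in (F3) has energy $8\pi$, so Lemma \ref{gap} gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $p\in\cS$ be a limit of singular points $q_k\neq p$. Blowing up at $p$ at the scales $|q_k-p|$ gives a tangent with a singular point on the unit sphere. By Theorem \ref{main3} it is a hedgehog, so $p\in\Sigma$.

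Thus the closed set $\cS\setminus\Sigma$ consists of isolated points of $\cS$, and it is finite. It follows that $\Sigma$ is compact. By Theorem \ref{main1} it is a finite disjoint union of smooth embedded circles. At a point of $\cS\setminus\Sigma$, every tangent is smooth away from the origin by Theorem \ref{main3}, and (C2) identifies it. The examples are given in Proposition \ref{examples}.
\end{proof}

\section{Examples and a problem}
Orientability is enough for the existence of minimizers, so the theorems above apply to every closed oriented manifold of even dimension at least four.

\begin{prop}
A closed oriented Riemannian manifold of even dimension carries an energy-minimizing admissible almost complex structure.
\end{prop}

\begin{proof}
Triangulate $M$. The fiber $Z$ of the twistor bundle is connected and simply connected, so the bundle has a Lipschitz section over the $2$-skeleton. Proceed by induction on $k\geq3$. Trivialize the bundle over each $k$-simplex, and extend the section from the boundary so that it is constant along rays from the barycenter. Since $k>2$, this extension of a $W^{1,2}$ map is again $W^{1,2}$, with the given trace. We obtain an admissible structure. The direct method then gives a minimizer, as in \cite[Section 2]{He}.
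\end{proof}

The first of the next two examples is in \cite[Section 6]{He}. The proof of minimality is the argument of Bor--Hern\'andez-Lamoneda--Salvai \cite{BHS}.

\begin{prop}\label{examples}
On the round $S^4$, the complex structures given by the conformal identifications
\[
S^4\setminus\{\mathrm{pt}\}\cong\C^2,\qquad S^4\setminus S^1\cong S^2\times H^2
\]
are energy-minimizing. Their singular sets are the point and the great circle, respectively.
\end{prop}

\begin{proof}
Here $\nabla$ is the Levi-Civita connection. The fundamental form $\varpi$ of an admissible structure is self-dual for one of the two orientations, and $|\varpi|^2=2$. The Weitzenb\"ock formula extends to $W^{1,2}$ forms by density and gives
\[
2\int|d\varpi|^2=\int|\nabla\varpi|^2+4\int|\varpi|^2 .
\]
In dimension four, $|d\varpi|^2\leq|\nabla\varpi|^2$ pointwise, with equality where the Nijenhuis tensor vanishes. Thus $\int|\nabla\varpi|^2\geq8\,\mathrm{Vol}(S^4)$, with equality for structures that are integrable almost everywhere.

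Both examples are conformally K\"ahler off the removed set. If $s$ is the distance to that set, then $|\nabla\varpi|^2$ equals $4\cot^2(s/2)$ in the first case and $4\cot^2s$ in the second. So both structures are admissible and attain the lower bound. Their gradients blow up exactly on the removed sets.
\end{proof}

For $m\geq8$ our results do not cover points of the top stratum of density at least $2\Theta_m$. Whether such points can occur is the following question, which we have not settled.

\begin{pl}\label{problem}
For $n\geq4$, is every nonconstant minimizing cone $\R^3\to SO(2n)/U(n)$ a hedgehog? In particular, is the direct sum of two hedgehogs on $\mathbb H\oplus\mathbb H$ minimizing in $SO(8)/U(4)$?
\end{pl}

An affirmative answer to the first question would extend Theorem \ref{main1}(3) to all dimensions, with no change in the proof.

\begin{thebibliography}{99}
\bibitem{BHS} G. Bor, L. Hern\'andez-Lamoneda, M. Salvai, \emph{Orthogonal almost-complex structures of minimal energy}, Geom. Dedicata 127 (2007), 75--85.
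\bibitem{BCL} H. Brezis, J.-M. Coron, E. Lieb, \emph{Harmonic maps with defects}, Comm. Math. Phys. 107 (1986), 649--705.
\bibitem{GGZ} M. Gianocca, A. Guerra, D. Ziener, \emph{Minimizing tangent maps into complex projective space}, arXiv:2610.13214.
\bibitem{GLX} C.-Y. Guo, M.-L. Liu, C.-L. Xiang, \emph{Quantitative stratification and optimal regularity for harmonic almost complex structures}, preprint (cited from memory; not used in the proofs).
\bibitem{HKL} R. Hardt, D. Kinderlehrer, F.-H. Lin, \emph{Stable defects of minimizers of constrained variational principles}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 5 (1988), 297--322.
\bibitem{HL} R. Hardt, F.-H. Lin, \emph{The singular set of an energy minimizing map from $B^4$ to $S^2$}, Manuscripta Math. 69 (1990), 275--289.
\bibitem{He} W. He, \emph{Energy minimizing harmonic almost complex structures}, arXiv:1907.12211.
\bibitem{Lu} S. Luckhaus, \emph{Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold}, Indiana Univ. Math. J. 37 (1988), 349--367.
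\bibitem{Mi} M. Mi\'skiewicz, \emph{On H\"older regularity of the singular set of energy minimizing harmonic maps into closed manifolds}, arXiv:1806.08607.
\bibitem{NV} A. Naber, D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. 185 (2017), 131--227.
\bibitem{SU} R. Schoen, K. Uhlenbeck, \emph{A regularity theory for harmonic maps}, J. Differential Geom. 17 (1982), 307--335.
\bibitem{Si1} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993), 585--652.
\bibitem{Si2} L. Simon, \emph{Theorems on regularity and singularity of energy minimizing maps}, Birkh\"auser, Basel, 1996.
\bibitem{SY} Y.-T. Siu, S.-T. Yau, \emph{Compact K\"ahler manifolds of positive bisectional curvature}, Invent. Math. 59 (1980), 189--204.
\bibitem{Zh} D. Zheng, \emph{Mirror symmetry of Spencer-Hodge decompositions in constrained geometric systems: selected collisions and Weyl splittings}, arXiv:2506.05816, version of September 2026.
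\end{thebibliography}

\end{document}
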